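\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\x}{\mathbf{x}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\oeu}{\omega_{\mathrm{e}}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\negl}{O(R^{-\infty})}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Restriction in every dimension and signature]{Stein's Restriction Conjecture in Every Dimension and Signature}
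\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fourier extension operator of a compact smooth hypersurface in $\R^n$ with non-vanishing Gaussian curvature maps $L^p$ to $L^p$ for all $p>\frac{2n}{n-1}$, whatever the dimension and the signs of the principal curvatures. This gives Stein's restriction conjecture away from the scaling line. We deduce it from a sharp local smoothing estimate, which also yields the Bochner--Riesz conjecture and, for translation-invariant phase functions, the H\"ormander dichotomy conjecture of Guo--Wang--Zhang.

The proof replaces each real variable by a point of $\R^3$ and uses weights that are plurisuperharmonic in the quaternionic sense. A wave lifts to an almost closed differential form, and the Hodge--Riemann relations for the metric defined by the weight show that its weighted mass is essentially superharmonic in the three-dimensional time variable. These relations do not see the signature.
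\end{abstract}

\maketitle

\section{Introduction}

We start by recalling the restriction problem. Fix $n\geq 3$, and put $d=n-1$ and $p_n=\frac{2n}{n-1}$. Let $S\subset\R^n$ be a compact smooth hypersurface, possibly with boundary, whose Gaussian curvature vanishes nowhere. Its extension operator is
\begin{align}
E_Sf(\x)=\int_S e^{i\x\cdot\xi}f(\xi)\,dS(\xi).
\end{align}
If $S$ has $\sigma_+$ positive and $\sigma_-$ negative principal curvatures, its \emph{signature} is $\sigma=|\sigma_+-\sigma_-|$. We call $S$ \emph{definite} if $\sigma=n-1$. The following conjecture goes back to Stein \cite{Stein}.

\begin{conjecture}[Restriction conjecture]\label{conj: restriction}
If $p>p_n$ and $p\geq\frac{n+1}{n-1}q'$, then
\begin{align}\label{eq: restriction}
\|E_Sf\|_{L^p(\R^n)}\leq C\|f\|_{L^q(S)}.
\end{align}
\end{conjecture}

Most of the progress on Conjecture \ref{conj: restriction} concerns definite hypersurfaces (see \cite{BG,Guth,GWZ,WangWu} and their references). Following the solution of the Kakeya conjecture in $\R^3$ by Wang--Zahl \cite{WZ}, preprints of OpenAI announce the range $p=q>3$ for positively curved surfaces in $\R^3$ \cite{OAIrest} and the Bochner--Riesz conjecture in $\R^3$ \cite{OAIBR}.

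Less is known when the principal curvatures have both signs, because $S$ may then contain lines, and $\ell^2$ decoupling and transverse equidistribution both deteriorate. In $\R^3$ the range $p>22/7$ is due to Demeter--Wu \cite{DW} for the hyperbolic paraboloid and to Guo--Liu--Xi \cite{GLX26} for all negatively curved surfaces. In general dimensions, Hickman--Iliopoulou \cite{HI} obtained the range
\begin{align}
p=q>2\cdot\frac{\sigma+2(n+1)}{\sigma+2(n-1)}\quad(n\text{ odd}),\qquad
p=q>2\cdot\frac{\sigma+2n+3}{\sigma+2n-1}\quad(n\text{ even}).
\end{align}
For $\sigma=0$ this threshold is the Stein--Tomas exponent $2+\frac{4}{n-1}$, while the conjectured one is $2+\frac{2}{n-1}$. Ballesta-Yag\"ue--Hickman--Roy \cite{BHR} recently lowered the threshold by an unspecified amount for a class of analytic phases in odd dimensions. We obtain the conjectured threshold in all cases.

\begin{theorem}[Restriction in every dimension and signature]\label{thm: restriction}
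Let $S\subset\R^n$ be a compact smooth hypersurface with non-vanishing Gaussian curvature. Then \eqref{eq: restriction} holds whenever $p>p_n$ and $p>\frac{n+1}{n-1}q'$. In particular it holds for $p=q>\frac{2n}{n-1}$.
\end{theorem}

\subsection{Local smoothing and Bourgain's condition}

Let $a\in C_c^\infty(\R^d)$, and let $h$ be smooth and real-valued with $\det\nabla^2h\neq0$ on a neighborhood of the support of $a$. Consider the wave
\begin{align}\label{eq: wave}
u(t,x)=(2\pi)^{-d}\int e^{i(x\cdot\xi-th(\xi))}a(\xi)\hat f(\xi)\,d\xi .
\end{align}
Theorem \ref{thm: restriction} is a consequence of the next estimate. For $h=|\xi|^2$ it is the local smoothing conjecture for the Schr\"odinger equation (see \cite{Rogers}).

\begin{theorem}[Local smoothing]\label{thm: smoothing}
For all $p\geq p_n$, $\eps>0$ and $R\geq2$,
\begin{align}
\|u\|_{L^p([-R,R]\times\R^d)}\leq C_\eps R^{d(\frac12-\frac1p)+\eps}\|f\|_{L^p(\R^d)}.
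\end{align}
\end{theorem}

Our starting point was H\"ormander's problem, as presented by Nadjimzadah \cite{Nad}, whose terminology we use. A H\"ormander-type phase function $\phi$ and a bump function $a$ define the operators
\begin{align}
T^\lambda_\phi f(\x)=\int e^{i\lambda\phi(\x/\lambda,\xi)}a(\x/\lambda,\xi)f(\xi)\,d\xi .
\end{align}
Let $\Gamma=\bigwedge_j\partial_{\xi_j}\nabla_\x\phi$. \emph{Bourgain's condition} asks that $(\Gamma\cdot\nabla_\x)^2\nabla_\xi^2\phi$ be a scalar multiple of $(\Gamma\cdot\nabla_\x)\nabla_\xi^2\phi$ at each point. Guo--Wang--Zhang \cite{GWZ}, extending work of Bourgain \cite{Bourgain}, showed that this condition is necessary for $\|T^\lambda_\phi f\|_p\lesssim_\eps\lambda^\eps\|f\|_\infty$ to hold for all $p>p_n$. Their dichotomy conjecture says that it is also sufficient. We confirm this for the two model families, in every signature.

\begin{corollary}[H\"ormander dichotomy for the model phases]\label{cor: dichotomy}
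Let $\phi$ be a H\"ormander-type phase function of one of the following forms:
\begin{enumerate}
\item[(i)] $\phi=x\cdot\xi+\psi(t,\xi)$, and $\phi$ satisfies Bourgain's condition;
\item[(ii)] $\phi=t^{-1}g(x-t\xi)$ for $t$ near $1$, where $\det\nabla^2g\neq0$.
\end{enumerate}
Then $\|T^\lambda_\phi f\|_p\leq C_\eps\lambda^\eps\|f\|_p$ for all $p\geq p_n$ and $\eps>0$.
\end{corollary}

Thus the dichotomy conjecture holds for all translation-invariant phase functions. Case (ii) with $g(v)=\sqrt{1+|v|^2}$ gives the Bochner--Riesz conjecture in $\R^n$, by the Carleson--Sj\"olin reduction recalled in \cite[Section 1]{Nad}.

\begin{remark}
We do not treat the scaling line $p=\frac{n+1}{n-1}q'$ in Conjecture \ref{conj: restriction}. Nor do we treat phase functions whose curves cannot be straightened, such as the $\tan$-example of \cite{Nad}, so we do not prove the dichotomy conjecture in full.
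\end{remark}

\subsection{Plurisuperharmonic weights}

We enlarge space-time to $X_n=\R^n\times\CC^n=(\R^3)^n$. A point of $X_n$ is written $(t,x;s,y)$, where $(t,x)\in\R\times\R^d$ and $(s,y)\in\CC\times\CC^d$. Thus time becomes a variable $\tau=(t,s)\in\R^3$. We abbreviate $F(t,x;0,0)$ to $F(t,x)$, and write $\jb{z}=(1+|z|^2)^{1/2}$.

The weights we use are the \emph{plurisuperharmonic} functions on $X_n$ (Definition \ref{def: psh}). If $\R^3$ is viewed as the imaginary quaternions, these are the negatives of those quaternionic plurisubharmonic functions of Alesker \cite{Alesker} that do not depend on the real parts of the variables. Let $K=c_n\jb{\,\cdot\,}^{-3n-1}$, normalized to have integral $1$ on $X_n$. Our main estimate is the following.

\begin{theorem}[Weighted estimate]\label{thm: weighted}
Fix $A\geq1$ and $\eps>0$. Let $R\geq2$, and let $V>0$ be a plurisuperharmonic function on $X_n$ with $\sup V\leq R^A\inf V$. Put $U=V*K$. Then the wave \eqref{eq: wave} satisfies
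\begin{align}\label{eq: weighted}
\int_{-R}^R\int_{\R^d}U(t,x)|u(t,x)|^2\,\frac{dx\,dt}{\jb t}\leq CR^\eps\int_{\R^d}U(0,x)|f(x)|^2\,dx,
\end{align}
where $C$ depends only on $A,\eps,h$ and $a$.
\end{theorem}

To apply it we need to majorize an arbitrary weight, with control in $L^n$. Note that $n$ is the exponent dual to $p_n/2$.

\begin{proposition}[Plurisuperharmonic majorants]\label{prop: majorant}
Let $W\geq0$ be a smooth function on $X_n$ supported in the ball of radius $R$ about the origin. There is a plurisuperharmonic function $V$ with $W\leq V\leq\|W\|_\infty$ such that, for all $\eta>0$,
\begin{align}
\int_{\{|\tau|\leq1,\,|y|\leq1\}}(V-\eta)_+^n\leq C_n\log^d\Big(2+\frac{R\|W\|_\infty}{\eta}\Big)\int_{X_n}\frac{|\nabla^2W|^n}{\jb\tau}.
\end{align}
\end{proposition}

\begin{remark}
The Kakeya-type content of the argument is in Proposition \ref{prop: majorant}. The restriction of $V$ to a thickened line $\{(t,x+tv;s,sv)\}\cong\R^3$ is superharmonic, and the Newtonian potential of a segment in $\R^3$ diverges only logarithmically. So for $W$ varying at unit scale, $V$ dominates the averages of $W$ along lines up to a logarithm. In this sense Theorem \ref{thm: weighted} is a substitute for the weighted conjectures of Stein and Mizohata--Takeuchi, which are false in general \cite{MT}.
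\end{remark}

\subsection{The signature and the Hodge--Riemann relations}

We outline the proof of Theorem \ref{thm: weighted}. We lift $u$ to an almost closed $d$-form $\beta$ on a region of $X_n$. On the slice over $\tau=(t,s)$, this form is essentially the wave packet transform of $u(t,\cdot)$ with packets of width $|s|^{1/2}$. One would like the $U$-weighted mass of $\beta$ on this slice to be a superharmonic function of $\tau$, since \eqref{eq: weighted} would then follow from Green's formula.

In indefinite signature one cannot expect this. For $h=\xi_1\xi_2$ a wave can stay in a slab of thickness $1$ for a long time, and round wave packets smear it to thickness $|s|^{1/2}$. The shape of the packets has to depend on the weight, and vary from point to point.

Hodge theory makes this choice for us. After a small modification, the Hessian of $U$ is a metric on each slice, and we replace $\beta$ by its harmonic representative for this metric. Up to negligible errors that representative is primitive. The quaternionic Hodge--Riemann form is positive on \emph{all} primitive forms, and this gives the superharmonicity (Proposition \ref{prop: superharmonic}). The signature of $h$ affects only the value of one complex matrix square root.

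The tools come from several places. The operators $D,D'$ below are twisted versions of the pair of differentials in quaternionic pluripotential theory \cite{AV,WanWang}, and the K\"ahler identities for such pairs are due to Verbitsky \cite{Verbitsky}. The spectral gap argument is that of Gromov \cite{Gromov} and Donnelly--Fefferman \cite{DF}. Choosing primitive representatives to obtain positivity on the base of a fibration is an idea of Berndtsson \cite{Berndtsson}. Our Gaussian forms are the ground states of the quadratic Landau--Ginzburg model (see \cite{CV}). Proposition \ref{prop: majorant} adapts the translation argument of Bedford--Taylor \cite{BT} and an inequality of B{\l}ocki \cite{Blocki}. The use of $\R^3$ was suggested by Arsovski's proof of the $p$-adic Kakeya conjecture \cite{Arsovski}, in which the valuation of a difference $\zeta^a-\zeta^b$ of roots of unity is proportional to the Newtonian kernel $|a-b|_p^{-1}$.

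\subsection{Organization of article}
\begin{itemize}
\item Section \ref{sec: forms} sets up the calculus of forms and defines plurisuperharmonic functions.
\item Section \ref{sec: majorant} contains the proof of Proposition \ref{prop: majorant}.
\item Section \ref{sec: hodge} develops the Hodge theory that we need on a single slice.
\item Section \ref{sec: weighted} contains the proof of Theorem \ref{thm: weighted}.
\item Section \ref{sec: deductions} deduces Theorem \ref{thm: smoothing}, Theorem \ref{thm: restriction} and Corollary \ref{cor: dichotomy}.
\end{itemize}

\section{Forms and plurisuperharmonic functions}\label{sec: forms}

Let $X_N=\R^N\times\CC^N$, with coordinates $(x,y)$. By a \emph{form} we mean a complex differential form in $y$ whose coefficients may also depend on $x$. No factors $dx_j$ occur. Put
\begin{align}
\oeu=\sum_jdy_j\wedge d\bar y_j,\qquad\Theta=\oeu^N/N!,
\end{align}
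and let $\int F\Theta$ be the Lebesgue integral of $F$ over $X_N$. Let $J$ be the conjugate-linear automorphism of the exterior algebra with $J\,dy_j=d\bar y_j$ and $J\,d\bar y_j=-dy_j$. Then $J\Theta=\Theta$, and $J^2=(-1)^k$ in degree $k$.

\subsection{Two differentials}
For a holomorphic function $G(y)$, write $G_j=\partial G/\partial y_j$ and define
\begin{align}\label{eq: D}
D=\bar\partial+\tfrac12\sum_jdy_j\wedge(\partial_{x_j}-iG_j),\qquad
D'=\partial-\tfrac12\sum_jd\bar y_j\wedge(\partial_{x_j}-i\overline{G_j}),
\end{align}
where $\partial,\bar\partial$ act in $y$. We call $G$ the \emph{charge}. Each form below comes with a charge, which is the one used when $D$ or $D'$ is applied to it. Real functions have charge $0$, charges add under wedge products, and $J$ changes the sign of the charge. With this convention $D$ and $D'$ obey the graded Leibniz rule, and
\begin{align}\label{eq: relations}
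D^2=D'^2=DD'+D'D=0,\qquad JD'=DJ,\qquad JD=-D'J.
\end{align}
The first three identities hold because $G_j$ is holomorphic and $\partial_{y_k}G_j$ is symmetric in $j,k$. The last two are read off from \eqref{eq: D}. If $\alpha$ has degree $2N-1$, charge $0$ and compact support, then $\int D\alpha=\int D'\alpha=0$.

\subsection{Positivity}
A $2$-form $\omega$ is \emph{real} if $J\omega=\omega$. Real $2$-forms correspond to quaternionic Hermitian matrices (see \cite{AV,WangLA}). By the spectral theorem, at each point a real $2$-form equals $\sum_j\mu_je_j\wedge Je_j$, where $\mu_j\in\R$ and $\sum_je_j\wedge Je_j=\oeu$. We write $\omega\geq0$ if all $\mu_j\geq0$, and $\omega>0$ if all $\mu_j>0$. The nonnegative forms are exactly the sums of forms $e\wedge Je$, and a product of $N$ of them is a nonnegative multiple of $\Theta$.

For a real function $F$, put $\Omega_F=DD'F$. This is a real $2$-form annihilated by $D$ and $D'$. From \eqref{eq: D} we find the following.
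\begin{itemize}
\item $\Omega_F\wedge\oeu^{N-1}=-\frac14(N-1)!\,\Delta F\,\Theta$, where $\Delta$ is the Laplacian of $\R^{3N}$.
\item If $F$ depends only on $(x_j,y_j)\in\R^3$, then $\Omega_F=-\frac14\Delta F\,dy_j\wedge d\bar y_j$.
\item If $F$ depends only on $y$, then $\Omega_F=-\partial\bar\partial F$. In particular
\begin{align}\label{eq: FS}
\Omega_{-\log(1+|y|^2)}\geq\jb y^{-4}\oeu.
\end{align}
\end{itemize}
We also have the chain rule
\begin{align}\label{eq: chain}
\Omega_{\chi(F_1,\dots,F_m)}=\sum_i\partial_i\chi\;\Omega_{F_i}-\sum_{i,j}\partial_i\partial_j\chi\;D'F_i\wedge JD'F_j .
\end{align}
The last sum is nonnegative wherever $\nabla^2\chi\geq0$. Taking the $F_i$ to be the real coordinates, we see that $\Omega_F\leq0$ at any point where $\nabla^2F\geq0$.

\begin{definition}[Plurisuperharmonic function]\label{def: psh}
A continuous real function $V$ on an open subset of $X_N$ is \emph{plurisuperharmonic} if $\Omega_V\geq0$ in the sense of distributions.
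\end{definition}

Such functions are superharmonic. The class is a translation-invariant convex cone, closed under locally uniform limits. By \eqref{eq: chain} and mollification, a concave function of several plurisuperharmonic functions that is nondecreasing in each of them is plurisuperharmonic. This applies in particular to the minimum.

\section{Proof of Proposition \ref{prop: majorant}}\label{sec: majorant}

\begin{proof}
Let $\mathcal F$ be the family of plurisuperharmonic functions on $X_n$ that are at least $W$, and let $V=\inf\mathcal F$. Then $W\leq V\leq\|W\|_\infty$. Write $z\in X_n$ as $(z_1,\dots,z_n)$ with $z_j\in\R^3$. Each function $\|W\|_\infty\min(1,R/|z_j|)$ lies in $\mathcal F$, so
\begin{align}\label{eq: decay}
V(z)\leq\sqrt n\,R\|W\|_\infty/|z|.
\end{align}

\noindent\textbf{Step 1: Regularity.}

If $V_1,V_2\in\mathcal F$ and $b\in X_n$, then $\mathcal F$ contains
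\begin{align*}
V_1(\cdot+b)+\|\nabla W\|_\infty|b|\quad\text{and}\quad\tfrac12\big(V_1(\cdot+b)+V_2(\cdot-b)\big)+\|\nabla^2W\|_\infty|b|^2.
\end{align*}
Taking infima shows that $V$ is Lipschitz and that $\nabla^2V$ is bounded below. Since $\mathcal F$ is closed under minima, Dini's theorem shows that $V$ is a locally uniform limit of members of $\mathcal F$. Hence $V\in\mathcal F$. In particular $\Delta V\leq0$, so $\nabla^2V\in L^\infty$, and $V$ is twice differentiable almost everywhere.

\noindent\textbf{Step 2: The Monge--Amp\`ere measure.}

We claim that almost everywhere
\begin{align}\label{eq: MA}
\Omega_V^n\leq C_n|\nabla^2W|^n\,\Theta .
\end{align}
Let $z_0$ be a point where $V$ is twice differentiable and $\Omega_V\geq0$. If $V(z_0)=W(z_0)$, then $\nabla^2(V-W)\geq0$ at $z_0$. Thus $0\leq\Omega_V\leq\Omega_W$ there, which gives \eqref{eq: MA}.

Suppose next that $V(z_0)>W(z_0)$ and $\Omega_V(z_0)>0$. Let $Q$ be the second order Taylor polynomial of $V$ at $z_0$ plus $c(|z-z_0|^2-r^2/2)$. Fix $c>0$ so small that $\Omega_Q\geq0$. For small $r$ we have $Q>W$ on $B(z_0,r)$, $Q>V$ near $\partial B(z_0,r)$, and $Q(z_0)<V(z_0)$. Replacing $V$ by $\min(V,Q)$ in this ball gives a smaller member of $\mathcal F$, which is absurd. So $\Omega_V^n=0$ at $z_0$ whenever $V(z_0)>W(z_0)$.

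\noindent\textbf{Step 3: Integrating by parts.}

Let $F=(V-\eta)_+$ and $R_1=2+\sqrt nR\|W\|_\infty/\eta$. By \eqref{eq: decay}, $F$ has compact support in $B(0,R_1)$. Put
\begin{align*}
P=\log(1+R_1^2)-\log(1+|y|^2),\qquad w=\jb\tau^{-1}.
\end{align*}
Both functions are plurisuperharmonic and positive on $B(0,R_1)$. We have $\Omega_w=\frac34\jb\tau^{-5}ds\wedge d\bar s$, so \eqref{eq: FS} gives $\Omega_w\wedge\Omega_P^d\geq c_n\Theta$ when $|\tau|,|y|\leq1$.

Assume for the moment that $V$ is smooth. For $k\geq1$ the function $F^k$ is a convex function of $V$, so \eqref{eq: chain} gives $\Omega_{F^k}\leq kF^{k-1}\Omega_V$ as distributions. Here $F^0$ means $1_{\{V>\eta\}}$. If $Q\in\{P,w\}$ and $\Pi$ is a product of $n-1$ factors taken from $\Omega_V,\Omega_P,\Omega_w$, then
\begin{align}
\int F^k\,\Omega_Q\wedge\Pi=\int Q\,\Omega_{F^k}\wedge\Pi\leq k\int QF^{k-1}\,\Omega_V\wedge\Pi .
\end{align}
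Use this with $Q=P$ for $k=n,\dots,2$, and then with $Q=w$ for $k=1$. The result is
\begin{align}\label{eq: blocki}
\int F^n\,\Omega_w\wedge\Omega_P^d\leq n!\,\log^d(1+R_1^2)\int_{B(0,R_1)}w\,\Omega_V^n .
\end{align}
In general, apply \eqref{eq: blocki} to mollifications of $V$. Their second derivatives converge boundedly and almost everywhere, so \eqref{eq: blocki} holds for $V$. Together with \eqref{eq: MA}, this proves the proposition.
\end{proof}

\section{Hodge theory on a slice}\label{sec: hodge}

In this section implicit constants depend only on $d$. Let $Y\subset X_d$ be open, fix a charge $G$, and let $\Phi$ be a smooth real function on $Y$ with $\omega:=\Omega_\Phi>0$.

At each point write $\omega=\sum_{j=1}^de_j\wedge Je_j$, and declare the basis $e_1,Je_1,\dots,e_d,Je_d$ orthonormal. This defines a Hermitian norm $|\cdot|=|\cdot|_\omega$ on forms, which depends only on $\omega$ and is preserved by $J$. For a $1$-form $e$, the bound $|e|^2\leq c$ is equivalent to $e\wedge Je\leq c\,\omega$. Put $\vol=\omega^d/d!$ and $\|\alpha\|^2=\int_Y|\alpha|^2\vol$. We make two assumptions:
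\begin{enumerate}
\item[(A1)] there is a smooth proper function $\chi:Y\to[0,\infty)$ with $|D'\chi|$ bounded;
\item[(A2)] $|D'\Phi|\leq\kappa$ on $Y$, for some constant $\kappa$.
\end{enumerate}
Assumption (A1) says that the metric is complete. It provides cutoffs $\chi_m\in C_c^\infty(Y)$ increasing to $1$ with $|D\chi_m|=|D'\chi_m|\to0$ uniformly. Hence $\int D\alpha=0$ whenever $\alpha$ has charge $0$ and $|\alpha|,|D\alpha|$ are integrable, and likewise for $D'$. By mollification, the Leibniz rule is valid for products of $L^2$ forms with $L^2$ differentials. So we may integrate such products by parts.

\subsection{The K\"ahler identities}
Let $L=\omega\wedge$ and let $\Lambda$ be its pointwise adjoint. We use the standard facts of symplectic linear algebra. In degree $k$ one has $[L,\Lambda]=k-d$. A form $\alpha$ of degree $k\leq d$ is \emph{primitive} if $\Lambda\alpha=0$, or equivalently $L^{d-k+1}\alpha=0$. Every form is a sum of terms $L^r\alpha$ with $\alpha$ primitive, and $L$ is bijective from degree $d-1$ to degree $d+1$.

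Define the conjugate-linear operator $*$ by $\alpha\wedge*\alpha'=\jb{\alpha,\alpha'}\vol$. Put $\varsigma_k=(-1)^{k(k-1)/2}$ and $L^{(r)}=L^r/r!$. Weil's formula takes the form $*=J\mathsf w$, where $\mathsf w$ is the linear involution given by
\begin{align}\label{eq: weil}
\mathsf wL^{(r)}\alpha=\varsigma_kL^{(d-k-r)}\alpha\qquad(\alpha\text{ primitive of degree }k).
\end{align}
For $\alpha=e_1\wedge\dots\wedge e_k$ this is a direct computation. The general case follows because the compact symplectic group commutes with $*$, $J$ and $L$, and acts irreducibly on the primitive $k$-forms.

In particular, let $j\in\{1,2\}$ and let $\alpha$ be any form of degree $k=d+1-j$. Its distance from the primitive forms is $O(|L^j\alpha|)$, so
\begin{align}\label{eq: HR pointwise}
\varsigma_k\,\omega^{j-1}\wedge\alpha\wedge J\alpha=\big(|\alpha|^2+O(|\alpha||L^j\alpha|)\big)\vol .
\end{align}

\begin{lemma}\label{lem: kahler}
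The formal adjoints of $D$ and $D'$ are $D^*=[D',\Lambda]$ and $D'^*=[\Lambda,D]$. The operator $\Box=DD^*+D^*D$ equals $D'D'^*+D'^*D'$, commutes with $L$ and $\Lambda$, and satisfies
\begin{align}\label{eq: box}
\Box=DD'\Lambda-D\Lambda D'+D^*D .
\end{align}
\end{lemma}

\begin{proof}
Integration by parts gives $*D^*=(-1)^kD*$ and $*D'^*=(-1)^kD'*$ in degree $k$. By \eqref{eq: relations}, this means $D^*=(-1)^k\mathsf wD'\mathsf w$ and $D'^*=-(-1)^k\mathsf wD\mathsf w$.

Let $E$ be $D$ or $D'$, so that $E$ commutes with $L$. Let $\alpha$ be primitive of degree $k$, and put $m=d-k$. Since $L^{m+1}E\alpha=0$, we have $E\alpha=\alpha_++L\alpha_-$ with $\alpha_\pm$ primitive. Using \eqref{eq: weil} and the formula $\Lambda L^{(r)}\alpha=(m-r+1)L^{(r-1)}\alpha$, we compute
\begin{align*}
(-1)^k\mathsf wE\mathsf wL^{(r)}\alpha=L^{(r-1)}\alpha_+-(m-r+1)L^{(r)}\alpha_-=[E,\Lambda]L^{(r)}\alpha .
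\end{align*}
This proves the formulas for the adjoints, and hence \eqref{eq: box}. Both Laplacians now expand to $DD'\Lambda-D\Lambda D'+D'\Lambda D+\Lambda DD'$. Finally $[L,D^*]=[D',[L,\Lambda]]=-D'$, so $[L,\Box]=-(DD'+D'D)=0$. Taking adjoints gives $[\Lambda,\Box]=0$.
\end{proof}

We regard $D$ and $D'$ as closed operators on $L^2$ with their maximal domains. By completeness, the square $\Box$ of the first order operator $D+D^*$ is essentially self-adjoint on compactly supported smooth forms \cite{Chernoff}. Its closure is therefore the Laplacian of the closed operator $D$, and also that of $D'$. So bounded functions of $\Box$ commute with $L,\Lambda,D,D'$ and $D^*$, and each of $\|D\alpha\|$, $\|D'\alpha\|$, $\|D^*\alpha\|$ is at most $\|\Box^{1/2}\alpha\|$. In particular \eqref{eq: box} extends to the domain of $\Box$.

\begin{lemma}\label{lem: gap}
There is $c_d>0$ such that $\Box\geq c_d\kappa^{-2}$ in every degree $k\neq d$.
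\end{lemma}

\begin{proof}
Since $\omega=DD'\Phi$, we have
\begin{align}\label{eq: L exact}
L\alpha=D(D'\Phi\wedge\alpha)+D'\Phi\wedge D\alpha .
\end{align}
Hence $|\jb{L\alpha_1,\alpha_2}_{L^2}|\leq\kappa(\|\alpha_1\|\|\Box^{1/2}\alpha_2\|+\|\Box^{1/2}\alpha_1\|\|\alpha_2\|)$. Apply this to both terms on the right of
\begin{align*}
(k-d)\|\alpha\|^2=\jb{L\Lambda\alpha,\alpha}_{L^2}-\jb{L\alpha,L\alpha}_{L^2}.
\end{align*}
As $L$ and $\Lambda$ are bounded and commute with $\Box$, we get $\|\alpha\|\lesssim\kappa\|\Box^{1/2}\alpha\|$.
\end{proof}

\subsection{Primitive representatives}
Let $\cG$ be the function of $\Box$ that equals $\Box^{-1}$ on the spectral interval $[c_d\kappa^{-2},\infty)$ and $0$ elsewhere. It inverts $\Box$ in degrees other than $d$. For $\alpha\in L^2$ define
\begin{align}
\alpha^\sharp=\alpha-DD'\cG\Lambda\alpha .
\end{align}
Then $\|\alpha^\sharp\|\lesssim\|\alpha\|$ and $\|D'\cG\Lambda\alpha\|\lesssim\kappa\|\alpha\|$.

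\begin{lemma}\label{lem: primitive}
Let $j\in\{1,2\}$, let $\alpha\in L^2$ have degree $d+1-j$, and put $F=L^j\alpha$. If $DF,D'F\in L^2$, then
\begin{align}\label{eq: defect}
L^j\alpha^\sharp=D^*\cG DF-D\Lambda\cG D'F .
\end{align}
In particular $\|L^j\alpha^\sharp\|\lesssim\kappa(\|DF\|+\|D'F\|)$.
\end{lemma}

\begin{proof}
In degree $k$ we have $[\Lambda,L^j]=j(d-k-j+1)L^{j-1}$, which vanishes for $k=d+1-j$. So $L^j\alpha^\sharp=F-DD'\Lambda\cG F$. The degree of $F$ exceeds $d$, so $F=\Box\cG F$. Now use \eqref{eq: box}.
\end{proof}

\begin{lemma}[Hodge--Riemann inequality]\label{lem: HR}
Let $\alpha\in L^2$ have degree $d-1$, and suppose that $DL\alpha,D'L\alpha\in L^2$. Then
\begin{align}
\varsigma_{d-1}\int_Y\omega\wedge\alpha\wedge J\alpha\geq-C_d\kappa\|\alpha\|\big(\|DL\alpha\|+\|D'L\alpha\|\big).
\end{align}
\end{lemma}

\begin{proof}
Consider the Hermitian form $Q(\alpha_1,\alpha_2)=\varsigma_{d-1}\int L\alpha_1\wedge J\alpha_2$. By \eqref{eq: HR pointwise} and Lemma \ref{lem: primitive} with $j=2$, the claimed lower bound holds for $Q(\alpha^\sharp,\alpha^\sharp)$. Write $\alpha-\alpha^\sharp=D\nu$ with $\nu=D'\cG\Lambda\alpha$. Then
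\begin{align*}
Q(\alpha,\alpha)-Q(\alpha^\sharp,\alpha^\sharp)=Q(\alpha^\sharp,D\nu)+\overline{Q(\alpha,D\nu)}.
\end{align*}
We have $JD\nu=-D'J\nu$ and $D'L\alpha^\sharp=D'L\alpha$. So after an integration by parts, each term on the right is $O(\|D'L\alpha\|\|\nu\|)$.
\end{proof}

\section{Proof of Theorem \ref{thm: weighted}}\label{sec: weighted}

We first fix notation. Let $0<\eps<1/2$ and $\lambda=R^\eps$. Implicit constants may depend on $A,\eps,h,a$. We write $B_1\lessapprox B_2$ if $B_1\lesssim\lambda^CB_2$ with $C$ depending \emph{only on $n$}. Since $\eps$ is arbitrary, it suffices to prove \eqref{eq: weighted} with $\lessapprox$ in place of $\leq CR^\eps$. In contrast, the exponent in $R^{O(1)}$ may depend on $A$, on $\eps$ and on the number of derivatives taken. A quantity is $\negl$ if it is $O_N(R^{-N})$ for every $N$.

Normalize $\sup V=1$ and put $\eta=R^{-A}$, so that $\eta\leq U\leq1$. The function $U$ is smooth and plurisuperharmonic, and it inherits from $K$ the bounds
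\begin{align}\label{eq: U bounds}
|\nabla^kU|\lesssim_kU,\qquad U(z)\lesssim\jb{z-z'}^{3n+1}U(z').
\end{align}
Call $m(\xi)$ \emph{moderate} if it is supported in a fixed ball and $|\partial^\alpha m|\lesssim\lambda^{|\alpha|}$ for $|\alpha|\leq5n$. Its inverse Fourier transform is then $\lessapprox\jb x^{-5n}$. By \eqref{eq: U bounds}, a moderate Fourier multiplier has norm $\lessapprox1$ on $L^2(U(t,x)^{\pm1}dx)$, for every $t$. This already proves the theorem for bounded $R$, so we assume that $R$ is large.

\subsection{Reduction to a polynomial Legendre transform}
Split $a$ into $O(\lambda^d)$ moderate pieces, each supported in a ball of radius $\lambda^{-1}$. Consider one piece $a_0$, with center $\xi_0$, and let $v_0=\nabla h(\xi_0)$. Let $g$ be the Taylor polynomial at $v_0$, of degree $\lceil1/\eps\rceil$, of the local Legendre transform of $h$. Let $h_0$ be the local Legendre transform of $g$. Then $h$ and $h_0$ have the same Taylor polynomial of that degree at $\xi_0$. Hence $e^{-it(h-h_0)}a_0$ is moderate for $|t|\leq R$.

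We may therefore replace $h$ by $h_0$. Thus we assume that for $\xi\in3B$, where $B$ is a small ball about $\xi_0$,
\begin{align}\label{eq: legendre}
\xi=\nabla g(v),\qquad h(\xi)=v\cdot\xi-g(v),\qquad\text{where }v=\nabla h(\xi).
\end{align}
The pairs $(g,v_0)$ range over a compact set on which $\det\nabla^2g(v_0)\neq0$. So the radius of $B$ and all constants below are uniform in $\xi_0$.

From now on $u$ is defined by $\hat u(t,\xi)=e^{-ith(\xi)}\hat f(\xi)$. It remains to show that, for $\hat f\in C_c^\infty(B)$ with $\|f\|_2=1$,
\begin{align}\label{eq: goal}
\int_{-R}^RI(t)\frac{dt}{\jb t}\lessapprox I(0),\qquad\text{where }I(t)=\int U(t,x)|u(t,x)|^2dx .
\end{align}
Since $I(0)\geq\eta$, additive errors of size $\negl$ are harmless.

\subsection{Lifting the wave to an almost closed form}
We work on $\cT\times Y\subset X_n$, where
\begin{align}
\cT=\{\tau=(t,s):|s|>\lambda,\ |\tau|<R^2\},\qquad Y=\{(x,y)\in X_d:|y|<R^3\},
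\end{align}
with the charge $G(s,y)=s\,g(y/s)$. We write $\bD,\bD'$ for the operators \eqref{eq: D} on $X_n$, and $D,D'$ for those on the slice $Y$ at a fixed $\tau$. Thus
\begin{align}\label{eq: total D}
\bD=D+d\bar s\wedge\partial_{\bar s}+\tfrac12ds\wedge(\partial_t-iG_s),\qquad
\bD'=D'+ds\wedge\partial_s-\tfrac12d\bar s\wedge(\partial_t-i\overline{G_s}).
\end{align}
A form on $\cT\times Y$ has four \emph{components}, which are forms on $Y$ depending on $\tau$:
\begin{align}
\alpha=\alpha_0+ds\wedge\alpha_1+d\bar s\wedge\alpha_2+ds\wedge d\bar s\wedge\alpha_3 .
\end{align}

Let $\xi$ and $v$ be as in \eqref{eq: legendre}, and put $z=y/s\in\CC^d$. By Taylor's formula,
\begin{align*}
g(z)-g(v)-\nabla g(v)\cdot(z-v)=(z-v)^TH(z,v)(z-v),
\end{align*}
where $H$ is a symmetric polynomial matrix and $H(v_0,v_0)=\frac12\nabla^2g(v_0)$. For $z,v$ near $v_0$ the spectrum of $-iH$ avoids $(-\infty,0]$, whatever the signature. So its principal square root is symmetric and holomorphic in $z$. Define
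\begin{align}
Z=\sqrt s\,(-iH(z,v))^{1/2}(z-v).
\end{align}
For a small constant $c$, and $B$ so small that $|v-v_0|<c/2$, the map $z\mapsto Z$ is biholomorphic on $\{|z-v_0|<2c\}$ and $|Z|\sim|s|^{1/2}|z-v|$ there. By \eqref{eq: legendre},
\begin{align}\label{eq: morse}
\sum_jZ_j^2=i\big(\xi\cdot y-h(\xi)s-G(s,y)\big).
\end{align}
Let $\psi$ be a real bump function supported in $\{|z-v_0|<2c\}$ and equal to $1$ on $\{|z-v_0|\leq c\}$. For $\hat f\in C_c^\infty(2B)$ define
\begin{align}
b_\xi&=\psi(z)\,e^{-|Z|^2}\bigwedge_{j=1}^d(dZ_j-d\bar Z_j),\\
\beta=\beta[f]&=(2\pi)^{-d}\int e^{i(x\cdot\xi-th(\xi))}\hat f(\xi)\,b_\xi\,d\xi ,
\end{align}
where the differentials are taken in $(s,y)$. We give $\beta$ the charge $G$. Changing the branch of $\sqrt s$ multiplies $\beta$ by $(-1)^d$. This causes no difficulty, because we work locally in $\tau$ and the function $M$ defined below is quadratic in $\beta$.

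\begin{lemma}\label{lem: lift}
Let $\hat f,\hat f'\in C_c^\infty(2B)$, with corresponding waves $u,u'$, and let $\tau\in\cT$.
\begin{enumerate}
\item[(a)] The form $\beta$ is supported where $|y|\lesssim|s|$. In $L^2(dx\,dy)$, $\beta$ and each of its derivatives have norm at most $R^{O(1)}\|f\|_2$, while $\bD\beta$, $\bD'\beta$ and each of their derivatives have norm $\negl\|f\|_2$.
\item[(b)] We have
\begin{align*}
\varsigma_d\int_Y\beta_0[f]\wedge J\beta_0[f']=\pi^d\int u(t,x)\overline{u'(t,x)}\,dx+\negl\|f\|_2\|f'\|_2 .
\end{align*}
\item[(c)] If $|s|\lesssim\lambda$, then $\int_YU^{\pm1}|\beta_0|_{\oeu}^2\,dx\,dy\lessapprox\int U(t,x)^{\pm1}|u(t,x)|^2dx$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b$ be a form independent of $(t,x)$. By \eqref{eq: morse}, applying $\bD$ or $\bD'$ to $e^{i(x\cdot\xi-th(\xi))}b$ amounts to applying to $b$ the operator
\begin{align*}
\bar\partial+\sum_jZ_j\,dZ_j\wedge\qquad\text{or}\qquad\partial+\sum_j\bar Z_j\,d\bar Z_j\wedge .
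\end{align*}
On $e^{-|Z|^2}\bigwedge(dZ_j-d\bar Z_j)$ these act by wedging with $\sum Z_j(dZ_j-d\bar Z_j)$ and $-\sum\bar Z_j(dZ_j-d\bar Z_j)$ respectively, so they annihilate it. Only the terms where $\psi$ is differentiated remain, and there $|Z|^2\gtrsim|s|>R^\eps$. Part (a) now follows from Plancherel's theorem in $x$.

On a slice, $(dZ_j-d\bar Z_j)\wedge J(dZ_j-d\bar Z_j)=2\,dZ_j\wedge d\bar Z_j$. So the integral in $y$ of $\varsigma_d\,b_\xi\wedge Jb_\xi$ is the integral of $2^d\psi^2e^{-2|Z|^2}$ in $Z$, which is $\pi^d+\negl$. This and Plancherel's theorem give (b).

For (c), note that $|s|+|y|\lesssim\lambda$ on the support of $\beta$. For fixed $(s,y)$, each coefficient of $\beta_0$ is obtained from $u(t,\cdot)$ by a moderate multiplier. Now use \eqref{eq: U bounds}.
\end{proof}

\subsection{The metric}
We modify $U$ so that Section \ref{sec: hodge} applies. Put $\delta=1/\log R$ and
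\begin{align*}
P=7\log R-\log(1+|y|^2),\qquad\varrho=1-R^{-6}|y|^2,\qquad\ell=3-\log\varrho,\qquad\Psi=1/\ell .
\end{align*}
On $\cT\times Y$ define
\begin{align}
\Phi=\Phi_1+\eta\Psi,\qquad\Phi_1=U^{1-2\delta}P^\delta,\qquad\Omega=\bD\bD'\Phi,
\end{align}
and let $\omega=DD'\Phi$ be the component $\Omega_0$. Since $P\sim\log R$ and $\eta\leq U\leq1$, we have $\Phi\sim\Phi_1\sim U$ and $|\nabla^k\Phi_1|\lesssim_kU$.

\begin{lemma}\label{lem: metric}
We have $\Omega\geq0$. On each slice \textup{(A1)} holds, and
\begin{gather}
\frac{U}{(\log R)^2\jb y^4}\,\oeu+\eta\,\Omega_\Psi\lesssim\omega\lesssim U\oeu+\eta\,\Omega_\Psi,\label{eq: metric bounds}\\
|D\Phi|^2=|D'\Phi|^2\lesssim\Phi\log R .\label{eq: gradient}
\end{gather}
In particular \textup{(A2)} holds with $\kappa^2\sim\log R$.
\end{lemma}

\begin{proof}
As a function of $\varrho\in(0,1]$, $\Psi$ has first derivative $\varrho^{-1}\ell^{-2}$ and second derivative at most $-\frac13\varrho^{-2}\ell^{-2}$. Since $\varrho$ is plurisuperharmonic, \eqref{eq: chain} gives
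\begin{align}\label{eq: Psi}
\Omega_\Psi\geq\tfrac13D'\log\ell\wedge JD'\log\ell\geq\Psi^{-1}D'\Psi\wedge JD'\Psi .
\end{align}
The function $\Phi_1$ is concave and increasing in $(U,P)$. So \eqref{eq: chain} gives $\Omega_{\Phi_1}\geq\delta\Phi_1P^{-1}\Omega_P$. With \eqref{eq: FS}, this proves $\Omega\geq0$ and \eqref{eq: metric bounds}. By \eqref{eq: metric bounds} and \eqref{eq: Psi}, (A1) holds with $\chi=\jb x+\log\ell$.

Finally, $\Phi_1=\Phi_2^{1-\delta}$, where $\Phi_2$ is a weighted geometric mean of $U$ and $P$ and is therefore plurisuperharmonic. On a slice, \eqref{eq: chain} gives $\Omega_{\Phi_1}\geq\delta\Phi_1^{-1}D'\Phi_1\wedge JD'\Phi_1$. Thus $|D'\Phi_1|^2\leq\Phi_1/\delta$. Similarly $|D'(\eta\Psi)|^2\leq\eta\Psi$ by \eqref{eq: Psi}.
\end{proof}

The form $\omega_*=\oeu+\Omega_\Psi$ is independent of $\tau$. We have $R^{-O(1)}\omega_*\leq\omega\lesssim\omega_*$, so all slices have the same $L^2$ space, with norms equivalent up to $R^{O(1)}$. Because $\Psi$ does not depend on $\tau$, the $\tau$-derivatives of $\omega$ and the components $\Omega_1,\Omega_2,\Omega_3$ are bounded with respect to $\omega_*$.

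Call a family of forms or bounded operators \emph{tame} if it is a smooth function of $\tau$ in the norm topology, and it and each of its $\tau$-derivatives have norm at most $R^{O(1)}$. Call it \emph{negligible} if these norms are $\negl$. Products of tame families are tame. So is the inverse of a tame family, provided the inverse has norm at most $R^{O(1)}$.

\begin{lemma}\label{lem: tame}
On forms of degree other than $d$, the operators $\cG$ and $D\cG$ are tame.
\end{lemma}

\begin{proof}
The $L^2$ inner product of $\omega$ is a tame sesquilinear form, by the preceding remarks. The operator $D$ differs from its version with charge $0$ by wedging with $-\frac i2\sum G_j\,dy_j$. This is a tame bounded operator, since $g$ is a polynomial and $|y|<R^3$. Hence the domain $\mathcal D$ of $D$ does not depend on $\tau$. Give it the graph norm for charge $0$ and the metric $\omega_*$. Then $D:\mathcal D\to L^2$ is tame.

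The form $\jb{\alpha,\alpha'}_{L^2}+\jb{D\alpha,D\alpha'}_{L^2}$ on $\mathcal D$ is tame, and coercive with constant $R^{-O(1)}$. By the Lax--Milgram lemma, $1+D^*D:\mathcal D\to\mathcal D^*$ has a tame inverse $P_1$. It follows that $P_1$, $DP_1$ and
\begin{align*}
P_2:=(1+DD^*)^{-1}=1-DP_1D^*
\end{align*}
are tame on $L^2$. Since $D^2=0$, we have $(1+\Box)^{-1}=P_1P_2$. In degrees other than $d$, Lemma \ref{lem: gap} gives $\|(1-P_1P_2)^{-1}\|\lesssim\log R$, and $\cG=P_1P_2(1-P_1P_2)^{-1}$.
\end{proof}

\subsection{Superharmonicity of the mass}
Let $f$ be as in \eqref{eq: goal} and $\beta=\beta[f]$. Define
\begin{align}
\gamma=\cG\Lambda\beta_0,\qquad\tilde\beta=\beta-\bD\bD'\gamma,\qquad M(\tau)=\varsigma_d\int_Y\Phi\,\tilde\beta_0\wedge J\tilde\beta_0 .
\end{align}
Here $\gamma$ is computed on each slice, and then regarded as a $(d-2)$-form on $\cT\times Y$. Note that $\tilde\beta_0=\beta_0^\sharp$.

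\begin{lemma}\label{lem: corrected}
The components of $\tilde\beta$ are tame. The form $L\tilde\beta_0$ and the components of $\bD\tilde\beta$, $\bD'\tilde\beta$ and $\bD\bD'\tilde\beta$ are negligible. The function $M$ is smooth and real, and
\begin{align}\label{eq: M positive}
M(\tau)=\int_Y\Phi|\tilde\beta_0|^2\vol+\negl .
\end{align}
\end{lemma}

\begin{proof}
On the support of $\beta$ we have $|y|\lesssim R^2$. There $\omega\geq R^{-O(1)}\oeu$, and all derivatives of $\omega$ are bounded. So $\Lambda\beta_0$, $D\Lambda\beta_0$ and $D'\Lambda\beta_0$ are tame, by Lemma \ref{lem: lift}(a). They have degree less than $d$. By Lemma \ref{lem: tame}, the forms
\begin{align*}
\gamma,\qquad D\gamma=\cG D\Lambda\beta_0,\qquad D'\gamma=\cG D'\Lambda\beta_0,\qquad DD'\gamma=D\cG D'\Lambda\beta_0
\end{align*}
are tame. By \eqref{eq: total D}, so are the components of $\tilde\beta$.

By \eqref{eq: relations}, $\bD\tilde\beta=\bD\beta$ and $\bD'\tilde\beta=\bD'\beta$, and Lemma \ref{lem: lift}(a) applies to these. By \eqref{eq: defect} with $j=1$,
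\begin{align*}
L\tilde\beta_0=\cG\big(D^*LD\beta_0-D\Lambda LD'\beta_0\big).
\end{align*}
The form in parentheses is negligible and has degree $d+2$, so $L\tilde\beta_0$ is negligible. The function $M$ is smooth because $\tilde\beta_0$ is tame, and real because $J$ fixes $\tilde\beta_0\wedge J\tilde\beta_0$. Finally \eqref{eq: M positive} follows from \eqref{eq: HR pointwise}.
\end{proof}

\begin{proposition}[Superharmonicity]\label{prop: superharmonic}
On $\cT\subset\R^3$ we have $\Delta M\leq\negl$.
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1: Integrating over the slices.}

Let $T=\varsigma_d\,\tilde\beta\wedge J\tilde\beta$, a form of charge $0$. By Lemma \ref{lem: corrected}, \eqref{eq: gradient} and the Leibniz rule, the components of $\Phi T$, $\bD'(\Phi T)$ and $\bD\bD'(\Phi T)$ are continuous in $\tau$ with values in $L^1(Y)$. Moreover, $\bD\bD'(\Phi T)$ is the sum of $\Omega\wedge T$ and of terms containing a factor $\bD\tilde\beta$, $\bD'\tilde\beta$ or $\bD\bD'\tilde\beta$, or its image under $J$. These terms are $\negl$ in $L^1(Y)$.

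Using the cutoffs $\chi_m$ from Section \ref{sec: hodge}, which may be taken independent of $\tau$, we see that integration over $Y$ commutes with $\bD$ and $\bD'$ on such forms. The integral of $\Phi T$ over $Y$ is $M$, and $\bD\bD'M=-\frac14\Delta M\,ds\wedge d\bar s$. Therefore
\begin{align}\label{eq: laplacian}
-\tfrac14\Delta M=\int_Y(\Omega\wedge T)_3+\negl .
\end{align}

\noindent\textbf{Step 2: Completing the square.}

Fix a point, and write $\omega=\sum e_j\wedge Je_j$. Since $\Omega$ is real, there are $\mu_j$ in the span of $ds,d\bar s$ and a real number $\theta$ such that
\begin{align*}
\Omega=\sum_j(e_j+\mu_j)\wedge J(e_j+\mu_j)+\theta\,ds\wedge d\bar s .
\end{align*}
We have $|\mu_j|,|\theta|\leq R^{O(1)}$, and $\theta\geq0$ because $\Omega^n\geq0$. Let $\alpha\mapsto\alpha^\uparrow$ be the algebra homomorphism that commutes with $J$ and sends $e_j$ to $e_j+\mu_j$. Then $\Omega=\omega^\uparrow+\theta\,ds\wedge d\bar s$, and we can write
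\begin{align*}
\tilde\beta=\tilde\beta_0^\uparrow+ds\wedge\alpha_1^\uparrow+d\bar s\wedge\alpha_2^\uparrow+ds\wedge d\bar s\wedge\alpha_3^\uparrow .
\end{align*}
Here $\alpha_1,\alpha_2,\alpha_3$ are forms on $Y$ of degrees $d-1,d-1,d-2$, with $\|\alpha_j\|\leq R^{O(1)}$. Multiplying out, and using $(-1)^{d-1}\varsigma_d=\varsigma_{d-1}$, we find
\begin{align}\label{eq: expansion}
(\Omega\wedge T)_3={}&\theta\,\varsigma_d\,\tilde\beta_0\wedge J\tilde\beta_0+\varsigma_d\big(L\tilde\beta_0\wedge J\alpha_3+\alpha_3\wedge JL\tilde\beta_0\big)\\
&+\varsigma_{d-1}\sum_{j=1}^2\omega\wedge\alpha_j\wedge J\alpha_j .\nonumber
\end{align}
Recall that $L\tilde\beta_0$ is negligible. By \eqref{eq: HR pointwise}, the first line on the right has integral at least $-\negl$.

\noindent\textbf{Step 3: Applying the Hodge--Riemann inequality.}

Let $\Xi=\Omega\wedge\tilde\beta$. Its component $\Xi_0=L\tilde\beta_0$ is negligible, as are the components of $\bD\Xi=\Omega\wedge\bD\beta$ and $\bD'\Xi=\Omega\wedge\bD'\beta$. By \eqref{eq: total D},
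\begin{align*}
(\bD\Xi)_1&=\tfrac12(\partial_t-iG_s)\Xi_0-D\Xi_1,&(\bD\Xi)_2&=\partial_{\bar s}\Xi_0-D\Xi_2,\\
(\bD'\Xi)_1&=\partial_s\Xi_0-D'\Xi_1,&(\bD'\Xi)_2&=-\tfrac12(\partial_t-i\overline{G_s})\Xi_0-D'\Xi_2 .
\end{align*}
Hence on each slice $\|D\Xi_j\|+\|D'\Xi_j\|=\negl$ for $j=1,2$. The forms $\Xi_j$ have degree $d+1$. So Lemma \ref{lem: HR} applies to $\alpha_j'=L^{-1}\Xi_j$ and gives
\begin{align*}
\varsigma_{d-1}\int_Y\omega\wedge\alpha'_j\wedge J\alpha'_j\geq-\negl .
\end{align*}
On the other hand, modulo multiples of $ds\wedge d\bar s$,
\begin{align*}
\Xi=(L\tilde\beta_0)^\uparrow+ds\wedge L\alpha_1+d\bar s\wedge L\alpha_2 .
\end{align*}
Thus $\|\alpha_j-\alpha_j'\|\leq R^{O(1)}\|L\tilde\beta_0\|=\negl$. So the second line of \eqref{eq: expansion} also has integral at least $-\negl$. The proposition now follows from \eqref{eq: laplacian}.
\end{proof}

\subsection{The mass near real times}

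\begin{lemma}\label{lem: comparison}
If $\tau=(t,s)\in\cT$ and $|s|\lesssim\lambda$, then
\begin{align}
M(\tau)\lessapprox I(t)+\negl\qquad\text{and}\qquad I(t)\lessapprox M(\tau)+\negl .
\end{align}
\end{lemma}

\begin{proof}
For a $d$-form $\alpha$, the density $|\alpha|^2\vol$ is unchanged when $\omega$ is multiplied by a positive function. By \eqref{eq: metric bounds}, $U\oeu\lessapprox\omega\lessapprox U\oeu$ on the support of $\beta$. So Lemma \ref{lem: lift}(c) gives, for every $\hat f'\in C_c^\infty(2B)$,
\begin{align}\label{eq: bottom}
\int_Y\Phi^{\pm1}|\beta_0[f']|^2\vol\lessapprox\int U(t,x)^{\pm1}|u'(t,x)|^2dx .
\end{align}
Put $N=\int\Phi|\beta_0|^2\vol$ and $\tilde N=\int\Phi|\tilde\beta_0|^2\vol$. Then $N\lessapprox I(t)$, and $M=\tilde N+\negl$ by \eqref{eq: M positive}.

\noindent\textbf{Step 1: The upper bound.}

In degree $d$ we have $L\Lambda=\Lambda L$. Using this, \eqref{eq: L exact} and \eqref{eq: gradient}, we get
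\begin{align*}
\|D'\gamma\|\leq\|\cG^{1/2}\Lambda\beta_0\|=\|\cG^{1/2}L\beta_0\|&\leq\|D'\Phi\wedge\beta_0\|+\negl\\
&\lesssim(N\log R)^{1/2}+\negl .
\end{align*}
Consider the Hermitian form $Q(\alpha_1,\alpha_2)=\varsigma_d\int\Phi\,\alpha_1\wedge J\alpha_2$. We have
\begin{align*}
M=Q(\beta_0,\beta_0)-Q(DD'\gamma,\tilde\beta_0)-\overline{Q(DD'\gamma,\beta_0)} .
\end{align*}
In the last two terms we integrate $D$ by parts. Since $DJ\tilde\beta_0=DJ\beta_0=JD'\beta_0$ is negligible, only the terms with $D\Phi$ matter. By \eqref{eq: gradient} and the Cauchy--Schwarz inequality,
\begin{align*}
\tilde N\lesssim N+(\log R)^{1/2}\|D'\gamma\|(N^{1/2}+\tilde N^{1/2})+\negl .
\end{align*}
Hence $\tilde N\lesssim(\log R)^2N+\negl$, which is the first claim.

\noindent\textbf{Step 2: The lower bound.}

Let $m\in C_c^\infty(2B)$ be real and equal to $1$ on $B$. Choose $f'$ so that $u'(t,\cdot)$ is the result of applying the multiplier $m$ to $U(t,\cdot)u(t,\cdot)$. At time $t$ we then have
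\begin{align*}
\int u\,\overline{u'}\,dx=I(t),\qquad\|f'\|_2^2\leq\int U^{-1}|u'|^2dx\lessapprox I(t).
\end{align*}
An integration by parts gives $\int DD'\gamma\wedge J\beta_0[f']=\negl\|f'\|_2$. So by Lemma \ref{lem: lift}(b),
\begin{align*}
\pi^dI(t)=\varsigma_d\int_Y\tilde\beta_0\wedge J\beta_0[f']+\negl\|f'\|_2 .
\end{align*}
By the Cauchy--Schwarz inequality and \eqref{eq: bottom}, the right side is $\lessapprox(\tilde N^{1/2}+\negl)I(t)^{1/2}$. This is the second claim.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm: weighted}]
We test Proposition \ref{prop: superharmonic} against an approximate Green's function. For $|s|>\lambda$ put $r=\log(|s|/\lambda)$ and $w=|\tau|^{-1-\eps}r^2$. Then
\begin{align}
\Delta w=|\tau|^{-1-\eps}\Big(\frac2{|s|^2}+\frac{(1+\eps)(\eps r^2-4r)}{|\tau|^2}\Big).
\end{align}
The second term in the bracket is nonnegative if $r\geq4/\eps$, and it is always at least $-8\eps^{-1}|\tau|^{-2}$. So there is a constant $C_1=C_1(\eps)$ such that $\Delta w\geq|\tau|^{-1-\eps}|s|^{-2}$ outside the set $\cT_0=\cT\cap\{|\tau|\leq C_1\lambda\}$. On $\cT_0$ we have $|\Delta w|\lesssim1$.

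The function $w_+=(w-R^{-2})_+$ has compact support in $\cT$, and is positive on
\begin{align*}
\cT_1=\{|t|\leq R,\ 2\lambda\leq|s|\leq3\lambda\}.
\end{align*}
By Kato's inequality, $\Delta w_+\geq1_{\{w_+>0\}}\Delta w$. Hence for a large constant $C_2$, the distribution $\mu=\Delta w_++C_21_{\cT_0}$ is a nonnegative measure, and $\mu\gtrsim\lambda^{-4}\jb t^{-1}d\tau$ on $\cT_1$. Its total mass is $C_2|\cT_0|\lesssim\lambda^3$. Since $M\geq-\negl$, we obtain
\begin{align*}
\lambda^{-4}\int_{\cT_1}M\,\frac{d\tau}{\jb t}\lesssim\int M\,d\mu+\negl=\int w_+\Delta M+C_2\int_{\cT_0}M+\negl .
\end{align*}
By Proposition \ref{prop: superharmonic}, $\int w_+\Delta M\leq\negl$. Lemma \ref{lem: comparison} now gives
\begin{align*}
\int_{-R}^RI(t)\frac{dt}{\jb t}\lessapprox\sup_{|t|\leq C_1\lambda}I(t)+\negl .
\end{align*}
For $|t|\leq C_1\lambda$ the multiplier $e^{-ith}$, cut off to $2B$, is moderate. So $I(t)\lessapprox I(0)$ for such $t$, by \eqref{eq: U bounds}. This proves \eqref{eq: goal}.
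\end{proof}

\section{Proofs of Theorems \ref{thm: smoothing} and \ref{thm: restriction} and Corollary \ref{cor: dichotomy}}\label{sec: deductions}

\subsection{Proof of Theorem \ref{thm: smoothing}}

\begin{proof}
For $|t|\leq R$, the convolution kernel of $f\mapsto u(t,\cdot)$ has bounded $L^2$ norm, and it is $O_N(|x|^{-N})$ for $|x|\geq CR$. Its $L^1$ norm is therefore $O(R^{d/2})$, which gives the case $p=\infty$. By interpolation we may assume $p=p_n$, in which case $d(\frac12-\frac1p)=\frac1p$. By the same kernel bound and translation invariance, it suffices to estimate $u$ on $[-R,R]^n$ when $f$ is supported in $B(0,CR)$.

Cover $[-R,R]^n$ by unit cubes $Q_k$ with centers $k=(k_0,k')\in\mathbb Z\times\mathbb Z^d$. We claim that
\begin{align}\label{eq: discrete}
\Big(\sum_k\jb{k_0}^{-1}\|u\|_{L^2(Q_k)}^p\Big)^{2/p}\lesssim_\eps R^\eps\|f\|_p^2 .
\end{align}
Each derivative of $u$ has the form \eqref{eq: wave} with another amplitude. So the Sobolev inequality upgrades $L^2(Q_k)$ to $L^\infty(Q_k)$ in \eqref{eq: discrete}. Since $\jb{k_0}\lesssim R$, the theorem follows from the claim.

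As $(p/2)'=n$, the left side of \eqref{eq: discrete} equals $\sum_k\jb{k_0}^{-1}w_k\|u\|^2_{L^2(Q_k)}$ for some $w_k\geq0$ with $\sum_k\jb{k_0}^{-1}w_k^n=1$. Let $\varphi\geq0$ be a fixed bump function on $X_n$, and put $W=\sum_kw_k\varphi(\cdot-k)$. Then $W\lesssim R$ and $\int|\nabla^2W|^n\jb\tau^{-1}\lesssim1$.

Let $V$ be given by Proposition \ref{prop: majorant}. Put $\eta=R^{-d}$ and $U=(V+\eta)*K$. Then $U\geq W*K\gtrsim w_k$ on $Q_k$. Theorem \ref{thm: weighted}, applied to $V+\eta$ with $2R$ in place of $R$, bounds the left side of \eqref{eq: discrete} by
\begin{align}\label{eq: initial}
C_\eps R^{\eps/2}\int U(0,x)|f(x)|^2dx .
\end{align}
Since $V$ is superharmonic and $K$ is a radial probability density, $U\leq V+\eta$. By \eqref{eq: U bounds}, it follows that $U(0,x)\lesssim\eta+F(x)$, where $F(x)$ is the average of $(V-\eta)_+$ over $|\tau|,|y|\leq1$. Proposition \ref{prop: majorant} gives $\|F\|_{L^n(\R^d)}\lesssim\log R$. Also $\eta\|f\|_2^2\lesssim\|f\|_p^2$, by the support condition. So H\"older's inequality bounds \eqref{eq: initial} by $C_\eps R^\eps\|f\|_p^2$.
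\end{proof}

\subsection{Proof of Theorem \ref{thm: restriction}}

We use Tao's $\eps$-removal lemma \cite[Theorem 1.2]{Tao}, in the form given in \cite[Theorem 5.3]{Kim}. It implies the following statement. Let $S$ be a compact smooth hypersurface with non-vanishing Gaussian curvature, and let $p_0\geq2$. If $\|E_Sf\|_{L^{p_0}(B_R)}\lesssim_\eps R^\eps\|f\|_{L^{p_0}(S)}$ for all $\eps>0$ and all balls $B_R$ of radius $R\geq2$, then $E_S$ maps $L^{p_0}(S)$ to $L^p(\R^n)$ for every $p>p_0$.

\begin{proof}
After a partition of unity and a rotation, we may replace $E_S$ by
\begin{align*}
Ef(t,x)=\int e^{i(x\cdot\xi-th(\xi))}f(\xi)\,d\xi,
\end{align*}
where $f$ is supported in a small ball near which $\nabla h$ is a diffeomorphism. Let $a$ be a bump function equal to $1$ on this ball and supported near it. We first prove that for all $p\geq p_n$,
\begin{align}\label{eq: local restriction}
\|Ef\|_{L^p(B_R)}\lesssim_\eps R^\eps\|f\|_p .
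\end{align}
We may center $B_R$ at the origin.

Let $\varphi$ be a bump function equal to $1$ on $B(0,C)$, with $C$ large. Define $f_1$ by $\check f_1(x)=\varphi(x/R)\check f(x)$, and put $f_R=af_1$. By the kernel bound above, $Ef-Ef_R=O(R^{-\infty})\|f\|_1$ on $B_R$. Moreover $\|f_R\|_2\lesssim\|f\|_2$ and $\|f_R\|_{C^k}\lesssim R^k\|f\|_\infty$. By stationary phase, there is $k=k(d)\geq1$ such that for all $T\geq1$,
\begin{align*}
\|Ef_R(T,\cdot)\|_\infty\lesssim T^{-d/2}\big(\|f_R\|_\infty+T^{-1}\|f_R\|_{C^k}\big).
\end{align*}
Take $T=R^k$. Interpolating with Plancherel's theorem, we get
\begin{align*}
\|Ef_R(T,\cdot)\|_p\lesssim T^{-d(\frac12-\frac1p)}\|f\|_p .
\end{align*}
Now apply Theorem \ref{thm: smoothing} with initial data $Ef_R(T,\cdot)$, on the time interval $|t-T|\leq2T$. This gives $\|Ef_R\|_{L^p(B_R)}\lesssim_\eps T^\eps\|f\|_p$, and \eqref{eq: local restriction} follows.

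By $\eps$-removal, $E_S$ maps $L^{p_n}(S)$ to $L^p(\R^n)$ for all $p>p_n$. Since $p_n=\frac{n+1}{n-1}p_n'$, interpolation with the trivial $L^1\to L^\infty$ bound and H\"older's inequality on $S$ give the stated range.
\end{proof}

\subsection{Proof of Corollary \ref{cor: dichotomy}}

\begin{proof}
The estimate is unaffected by diffeomorphisms in $\x$, and by adding to $\phi$ a function of $\x$ or a function of $\xi$. By a partition of unity and a Fourier series expansion, we may also replace the amplitude by any convenient smooth one that equals $1$ near a given point.

(i) We reduce to the extension operator; compare \cite{GLX25}. On functions of $(t,\xi)$ we have $\Gamma\cdot\nabla_\x=\pm\partial_t$. So Bourgain's condition is a linear differential equation in $t$ for $\partial_t\nabla^2_\xi\psi$, with a scalar coefficient. Hence
\begin{align*}
\partial_t\nabla_\xi^2\psi(t,\xi)=m(t,\xi)\nabla^2h(\xi),
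\end{align*}
where $m>0$ and $h=\partial_t\psi(t_0,\cdot)$ has nondegenerate Hessian. The symmetry of third derivatives gives $\partial_km\,\partial_i\partial_jh=\partial_jm\,\partial_i\partial_kh$. Contracting in $i,j$ with $(\nabla^2h)^{-1}$ gives $(d-1)\partial_km=0$, so $m$ depends only on $t$. Therefore
\begin{align*}
\phi=(x+b(t))\cdot\xi+c(t)h(\xi)+\psi_1(\xi)+\psi_2(t),\qquad c'=m>0 .
\end{align*}
The claim now follows from \eqref{eq: local restriction}.

(ii) The substitution $(x,t)\mapsto(x/t,1/t)$ turns $\phi$ into $t\,g((x-\xi)/t)$. Take the amplitude $a_1(t)a_2((x-\xi)/t)$, where $a_1$ and $a_2$ have small supports. Then
\begin{align*}
T^\lambda_\phi f(x,t)=\lambda^{-d}a_1(t/\lambda)\,\big(k_t*f(\cdot/\lambda)\big)(x),\qquad k_t(x)=e^{itg(x/t)}a_2(x/t),
\end{align*}
and $t\sim\lambda$ on the support. Let $h$ be the local Legendre transform of $g$. By stationary phase, $\hat k_t=t^{d/2}e^{-ith}a\,m_t$ up to an error that is $O(\lambda^{-\infty})$ in the Schwartz class. Here $a$ is a fixed bump function and $m_t$ is bounded in $C_c^\infty$, so $m_t$ is an $L^p$ multiplier uniformly in $t$. By Theorem \ref{thm: smoothing},
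\begin{align*}
\|T^\lambda_\phi f\|_p\lesssim_\eps\lambda^{-d}\,\lambda^{d/2}\,\lambda^{d(\frac12-\frac1p)+\eps}\,\lambda^{d/p}\|f\|_p=\lambda^\eps\|f\|_p .
\end{align*}
This proves the corollary.
\end{proof}

\begin{thebibliography}{CGK+26}

\bibitem[Ale03]{Alesker} S. Alesker, \emph{Non-commutative linear algebra and plurisubharmonic functions of quaternionic variables}, Bull. Sci. Math. 127 (2003).

\bibitem[AV06]{AV} S. Alesker and M. Verbitsky, \emph{Plurisubharmonic functions on hypercomplex manifolds and HKT-geometry}, J. Geom. Anal. 16 (2006).

\bibitem[Ars24]{Arsovski} B. Arsovski, \emph{The $p$-adic Kakeya conjecture}, J. Amer. Math. Soc. 37 (2024).

\bibitem[BHR26]{BHR} F. Ballesta-Yag\"ue, J. Hickman and H. Roy, \emph{Oscillatory integral operators of arbitrary signature: beyond the universal estimates}, arXiv:2611.26265.

\bibitem[BT76]{BT} E. Bedford and B. A. Taylor, \emph{The Dirichlet problem for a complex Monge--Amp\`ere equation}, Invent. Math. 37 (1976).

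\bibitem[Ber09]{Berndtsson} B. Berndtsson, \emph{Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. 169 (2009).

\bibitem[B{\l}o93]{Blocki} Z. B{\l}ocki, \emph{Estimates for the complex Monge--Amp\`ere operator}, Bull. Polish Acad. Sci. Math. 41 (1993).

\bibitem[Bou91]{Bourgain} J. Bourgain, \emph{$L^p$-estimates for oscillatory integrals in several variables}, Geom. Funct. Anal. 1 (1991).

\bibitem[BG11]{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).

\bibitem[CGK+26]{MT} H. Cairo, I. Gottlieb Fenves, V. Kova\v{c}, I. Oliveira, D. Zakharov and R. Zhang, \emph{Power loss for the local Mizohata--Takeuchi estimate on smooth hypersurfaces}, arXiv:2611.22465.

\bibitem[CV91]{CV} S. Cecotti and C. Vafa, \emph{Topological--anti-topological fusion}, Nuclear Phys. B 367 (1991).

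\bibitem[Che73]{Chernoff} P. R. Chernoff, \emph{Essential self-adjointness of powers of generators of hyperbolic equations}, J. Funct. Anal. 12 (1973).

\bibitem[DW25]{DW} C. Demeter and S. Wu, \emph{Restriction and decoupling estimates for the hyperbolic paraboloid in $\R^3$}, preprint, 2025.

\bibitem[DF83]{DF} H. Donnelly and C. Fefferman, \emph{$L^2$-cohomology and index theorem for the Bergman metric}, Ann. of Math. 118 (1983).

\bibitem[GLX25]{GLX25} C. Gao, D. Liu and Y. Xi, \emph{Curved Kakeya sets and Nikodym problems on manifolds}, arXiv:2503.11574.

\bibitem[Gro91]{Gromov} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. 33 (1991).

\bibitem[GLX26]{GLX26} S. Guo, D. Liu and Y. Xi, \emph{Restriction estimates for surfaces with negative curvature in $\R^3$}, arXiv:2606.16766.

\bibitem[GWZ24]{GWZ} S. Guo, H. Wang and R. Zhang, \emph{A dichotomy for H\"ormander-type oscillatory integral operators}, Invent. Math. 238 (2024).

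\bibitem[Gut18]{Guth} L. Guth, \emph{Restriction estimates using polynomial partitioning II}, Acta Math. 221 (2018).

\bibitem[HI22]{HI} J. Hickman and M. Iliopoulou, \emph{Sharp $L^p$ estimates for oscillatory integral operators of arbitrary signature}, Math. Z. 301 (2022).

\bibitem[Kim17]{Kim} J. Kim, \emph{Some remarks on Fourier restriction estimates}, arXiv:1702.01231.

\bibitem[Nad25]{Nad} A. Nadjimzadah, \emph{Bourgain's condition, sticky Kakeya, and new examples}, arXiv:2511.10918.

\bibitem[OAI26a]{OAIrest} OpenAI, \emph{Diagonal Fourier extension for positively curved surfaces in three dimensions}, preprint, September 2026, github.com/openai/math.

\bibitem[OAI26b]{OAIBR} OpenAI, \emph{Bochner--Riesz multipliers in three dimensions}, preprint, September 2026, github.com/openai/math.

\bibitem[Rog08]{Rogers} K. M. Rogers, \emph{A local smoothing estimate for the Schr\"odinger equation}, Adv. Math. 219 (2008).

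\bibitem[Ste79]{Stein} E. M. Stein, \emph{Some problems in harmonic analysis}, Proc. Sympos. Pure Math. 35, Part 1, Amer. Math. Soc., 1979.

\bibitem[Tao99]{Tao} T. Tao, \emph{The Bochner--Riesz conjecture implies the restriction conjecture}, Duke Math. J. 96 (1999).

\bibitem[Ver02]{Verbitsky} M. Verbitsky, \emph{HyperK\"ahler manifolds with torsion, supersymmetry and Hodge theory}, Asian J. Math. 6 (2002).

\bibitem[WW14]{WanWang} D. Wan and W. Wang, \emph{On quaternionic Monge--Amp\`ere operator, closed positive currents and Lelong--Jensen type formula on quaternionic space}, arXiv:1401.5291.

\bibitem[WW24]{WangWu} H. Wang and S. Wu, \emph{Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities}, arXiv:2411.08871.

\bibitem[WZ25]{WZ} H. Wang and J. Zahl, \emph{Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions}, arXiv:2502.17655.

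\bibitem[Wan18]{WangLA} W. Wang, \emph{The linear algebra in the quaternionic pluripotential theory}, arXiv:1805.07759.

\end{thebibliography}

\end{document}
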